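# A Constant-Factor Approximation for Generalized Minimum Manhattan Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ pairs of points in the plane, the generalized minimum Manhattan network problem asks for a shortest rectilinear network that contains an $L_1$-shortest path for every pair. Chepoi, Nouioua and Vaxès asked in 2008 whether it admits a constant-factor approximation. The best known ratio was $O(\log n)$. We give a deterministic polynomial-time constant-factor approximation, and show that the natural flow relaxation has constant integrality gap.

## 1. Introduction

A *network* is a finite union of horizontal and vertical segments. A *Manhattan path* between $s$ and $t$ is a rectilinear path of length $\|s-t\|_1$. In the *generalized minimum Manhattan network problem* (GMMN), we are given $n$ pairs $(s_i,t_i)$ of rational points in the plane. We seek a network of minimum length, OPT, that contains a Manhattan path for every pair.

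### Previous results

Two special cases have long had constant-factor approximations.

- If all pairs of a point set are given, the problem is NP-hard [5] and has a 2-approximation [4].
- If all pairs share a terminal, it is the rectilinear Steiner arborescence problem. This has a 2-approximation [12] and an approximation scheme [10].

Chepoi, Nouioua and Vaxès [4] introduced GMMN and asked for a constant-factor approximation. Das, Fleszar, Kobourov, Spoerhase, Veeramoni and Wolff [6] obtained the ratio $(6+\varepsilon)\log n$. Khan, Subramanian and Wiese [9] improved it to $(4+\varepsilon)\log n$, which to our knowledge is the best previous bound.

Funke and Seybold [8] bounded the ratio by a scale-diversity parameter that is logarithmic in the worst case. Masumura, Oki and Yamaguchi [11] solved special cases exactly and restated the constant-factor question. Antoniadis et al. [1] list even an $o(\log n)$-approximation as open. The known guarantee for the more general planar directed Steiner forest problem is polylogarithmic [2].

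### New result

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given a planar GMMN instance, returns a feasible network of length at most $1737\cdot\mathrm{LP}\le 1737\cdot\mathrm{OPT}$. Here $\mathrm{LP}$ is the value of the flow relaxation in Section 2.*

This answers the question of [4]. We have not optimized the constant.

### Approach

The logarithm in [6, 9] comes from a binary tree of cut-lines: each level is solved separately at cost $O(\mathrm{OPT})$.

Chen, Inkulu and Wang [3] met a similar obstacle in two-point $L_1$ shortest path queries, where a query point was attached to *gateways* on a cut-line at every level. They extended horizontal projections across the cut-lines of many levels. Most gateways then become redundant, because a monotone path through a gateway of another level replaces them.

Our construction has a similar sharing across levels, in two places.

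1. **Crossings (Section 3).** We cross the bounding rectangle of every pair by a monotone path from left to right, and by another from bottom to top. A few rectangles receive a path of their own. The others reuse these paths through projections, which are extended so that they serve other levels too.
2. **Escapes (Section 4).** We lead every terminal out of its rectangle along a monotone path. A terminal opens a gateway on its own cut-line only if it cannot join a path to an existing gateway of the same or a higher level.

Crossings and escapes together yield a Manhattan path for every pair.

No theorem of [3] is needed. The main new tool is a packing bound for *median paths* of the fractional solution (Lemma 4), which pays for all levels at once. From [6] we borrow a sweep with minimal piercing sets, and the idea of intersecting terminal paths with rectangle crossings. Counting along antidiagonal lines goes back to [12].

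## 2. The relaxation and its median paths

Let $G$ be the Hanan grid: the horizontal and vertical lines through the terminals, restricted to the terminals' bounding box. For pair $i$, orient the grid edges in its bounding rectangle $R_i$ from $s_i$ towards $t_i$. The relaxation is

$$
\min\ \sum_{e} |e|\,z_e
\quad\text{subject to}\quad
z\ge0,\qquad f^i \text{ is a unit } s_i\text{–}t_i \text{ flow in } R_i,\qquad f^i_e\le z_e .
$$

It has polynomial size.

**Lemma 2 (standard).** *Every feasible network can be replaced by a feasible subgraph of $G$ that is no longer. Hence $\mathrm{LP}\le\mathrm{OPT}$.*

*Proof.* Discard everything outside the bounding box. In each gap between consecutive terminal $x$-coordinates, choose a uniformly random threshold. Send coordinates below it to the left end of the gap, and the others to the right end. Do the same for $y$. Replace each segment by the segment joining the images of its endpoints.

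The coordinate maps are nondecreasing and fix the terminals, so feasibility is preserved. They are unbiased, so each segment keeps its length in expectation. ∎

Fix a feasible fractional solution of cost $Z=Z_h+Z_v$, split into its horizontal and vertical parts.

Write $p\le q$ for the coordinatewise order, and let $\tau(x,y)=x+y$. A *monotone path* is a rectilinear path that moves only right and up. **In Sections 2–4 we consider only pairs with $t_i$ strictly above and to the right of $s_i$.** Write

$$R_i=X_i\times Y_i,\qquad X_i=[\alpha_i,\beta_i],\qquad w_i=|X_i|,\qquad h_i=|Y_i|.$$

All rectangles are closed.

A *generic line* is a vertical line, a horizontal line, or an antidiagonal line $\{\tau=\text{const}\}$ that contains no vertex of $G$. It meets each monotone path of $G$ at most once. For a generic line $L$, let $\mu_L$ be the measure with mass $z_e$ at the point where $L$ crosses edge $e$. Write $|\mu_L|$ for its total mass. Then

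$$
\int|\mu_{\{x=c\}}|\,dc=Z_h,\qquad
\int|\mu_{\{y=c\}}|\,dc=Z_v,\qquad
\int|\mu_{\{\tau=c\}}|\,dc=Z. \tag{1}
$$

In the same way, the horizontal, vertical or total length of a network is the integral of its number of crossings with the corresponding lines.

Decompose $f^i$ into a probability distribution on polynomially many monotone $s_i$–$t_i$ paths. If $L$ separates $s_i$ from $t_i$, let $\rho_{i,L}$ be the distribution of the crossing point with $L$. It is supported on $R_i\cap L$ and satisfies $\rho_{i,L}\le\mu_L$. In particular,

$$\mu_L(R_i\cap L)\ge1. \tag{2}$$

A *median* of a distribution on a line is a point such that both closed half-lines at that point have probability at least $1/2$.

**Lemma 3.** *One can compute in polynomial time a monotone $s_i$–$t_i$ path $M_i$ in $G$ that crosses every generic line $L$ separating $s_i$ from $t_i$ at a median of $\rho_{i,L}$.*

*Proof.* Describe each path $P$ of the decomposition by the function $u_P(\tau)=y-x$. The pointwise lower median of these functions is

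$$\min_A\ \max_{P\in A}u_P(\tau),$$

where $A$ ranges over the sets of paths with probability at least $1/2$. This function is continuous and piecewise equal to one of the $u_P$. So it describes a monotone $s_i$–$t_i$ path $M_i$ in $G$. It can be computed by sorting the paths between consecutive $\tau$-values of grid vertices.

The claim holds for antidiagonal lines by definition. Now let $L$ be vertical or horizontal, and let $p=M_i\cap L$. Suppose a path meets the antidiagonal through $p$ weakly northwest of $p$. By monotonicity, it meets $L$ weakly above $p$ if $L$ is vertical, and weakly left of $p$ if $L$ is horizontal. The symmetric statement holds for southeast. Each of these two events has probability at least $1/2$. ∎

**Lemma 4 (median packing).** *Let $i_1,\dots,i_k$ be pairs separated by a generic line $L$, and put $m_a=M_{i_a}\cap L$. Suppose that $m_a\notin R_{i_b}$ whenever $a<b$. Then $k\le2|\mu_L|$.*

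*Proof.* Identify $L$ with $\mathbb R$, and write $\mu=\mu_L$ and $\rho_b=\rho_{i_b,L}$. Define

$$\phi_b=\mu((-\infty,m_b))+\tfrac12-\rho_b((-\infty,m_b)).$$

Since $\rho_b\le\mu$, we have $\phi_b\ge\frac12$. Since $m_b$ is also a median of $\rho_b$,

$$\mu((-\infty,m_b))\le\phi_b\le\mu((-\infty,m_b]).$$

Let $a<b$. The interval $R_{i_b}\cap L$ contains $m_b$ and the support of $\rho_b$, but not $m_a$. If $m_a<m_b$, then

$$\phi_b-\phi_a\ \ge\ \mu((m_a,m_b))+\tfrac12-\rho_b((-\infty,m_b))\ \ge\ \tfrac12 .$$

If $m_a>m_b$, then

$$\phi_a-\phi_b\ \ge\ \mu([m_b,m_a))-\tfrac12+\rho_b((-\infty,m_b))\ \ge\ \tfrac12 .$$

Thus the $k$ numbers $\phi_b$ lie in $[\frac12,|\mu_L|]$ and are pairwise at least $\frac12$ apart. ∎

The intervals $R_{i_b}\cap L$ in Lemma 4 may be nested to any depth. This is why the lemma can handle all levels together.

## 3. Crossings

A *horizontal crossing* of $R_i$ is a monotone path in $R_i$ from its left side to its right side. A *vertical crossing* goes from the bottom side to the top side.

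**Proposition 5.** *One can compute in polynomial time a network of length at most $702Z_h+6Z_v$ that contains a horizontal crossing of every $R_i$.*

The *level* of $R_i$ is $\lfloor\log_2w_i\rfloor$. Split the rectangles into three classes by level modulo 3. It suffices to handle one class with length $234Z_h+2Z_v$.

Order the class by decreasing level, and within a level by nondecreasing height. If $i$ precedes $j$, then

$$w_j<2w_i,\qquad\text{and}\qquad h_j<h_i\ \Longrightarrow\ w_j<w_i/4. \tag{3}$$

The implication holds because $h_j<h_i$ forces the two levels to differ, and so to differ by at least 3.

### 3.1 Construction

**Phase 1.** We create paths called *spines*, horizontal segments called *rails*, and rectangles called *requests*. Process the rectangles in order, and apply to $R_j$ the first rule that fits.

**(a)** If an existing request $X\times Y$ has $Y\subseteq Y_j$ and $|X\cap X_j|\ge w_j/4$, do nothing.

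**(b)** If $R_j$ meets no existing spine, create the spine $B_j$. It is the part of $M_j$ lying over the closed middle half of $X_j$. Also create two rails, at the heights of the two endpoints of $B_j$. The $x$-range of each rail is the middle half of $X_j$, extended by $2w_j$ on both sides.

**(c)** If $R_j$ meets an existing spine $B_i$ and $Y_j$ contains the height of an endpoint of $B_i$, do nothing.

**(d)** Otherwise, choose an existing spine $B_i$ that meets $R_j$. The interval $Y_j$ lies in the interior of the $y$-range of $B_i$. So $h_j<h_i$, and (3) gives $w_j<w_i/4$. Since $X_j$ meets the middle half of $X_i$,

$$X_j\subseteq X_i,\qquad Y_j\subseteq\operatorname{int}Y_i. \tag{4}$$

The part of $B_i$ in the strip $\mathbb R\times Y_j$ runs from a point $(a_j,\min Y_j)$ to a point $(b_j,\max Y_j)$. Since it meets $R_j$, we have $a_j\le\beta_j$ and $b_j\ge\alpha_j$.

- If $b_j<\beta_j$, create the *right request* $[b_j,\beta_j]\times Y_j$ of $B_i$.
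- If $a_j>\alpha_j$, create the *left request* $[\alpha_j,a_j]\times Y_j$ of $B_i$.

Both requests lie in $R_j$.

**Phase 2.** For each spine $B_i$, sweep its right requests from left to right. The request of $j$ is *active* at $x$ if $b_j\le x<\beta_j$. We maintain an inclusion-minimal set of heights that pierces the intervals $Y_j$ of the active requests.

At an abscissa $x$ where requests begin or end, first insert $\max Y_j$ for each request with $b_j=x$. Then delete heights until the set is again minimal. From its insertion to its deletion, each height traces a horizontal segment. We call it a *right projection*. Its left endpoint lies on $B_i$.

Just before $\beta_j$, some maintained height lies in $Y_j$. The corresponding projection starts at a point of $B_i$ with height in $Y_j$, hence at abscissa at most $b_j$. So **each right request of $B_i$ is crossed from side to side by one projection that starts on $B_i$.**

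Build left projections symmetrically, sweeping from right to left. Finally, *stretch* each projection by three times its length on each side. Output the spines, the rails and the stretched projections. All steps take polynomial time.

### 3.2 Feasibility

Suppose a projection has its height in $Y_j$ and covers at least a quarter of $X_j$. Then its stretched version crosses $R_j$. This settles rule (a).

Under rule (b), a rail of $B_j$ crosses $R_j$. Under rule (c), a rail of $B_i$ does, because $w_j<2w_i$.

Under rule (d), define two points $p,q$ of $B_i$ in the strip $\mathbb R\times Y_j$.

- If $j$ has a left request, $p$ is the endpoint on $B_i$ of a projection crossing it. Otherwise $p=(a_j,\min Y_j)$.
- If $j$ has a right request, $q$ is the endpoint on $B_i$ of a projection crossing it. Otherwise $q=(b_j,\max Y_j)$.

Suppose $p\le q$. Follow the left projection (if any), then $B_i$ from $p$ to $q$, then the right projection (if any). This monotone path stays in the strip and spans $X_j$. It therefore contains a horizontal crossing of $R_j$.

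Otherwise $q$ strictly precedes $p$ on $B_i$. Then both requests exist, because the default choices of $p$ and $q$ are the first and last points of $B_i$ in the strip. The $x$-ranges of the two projections together cover $X_j$. One of them covers at least half of $X_j$, so its stretched version crosses $R_j$.

### 3.3 Length

**Spines and rails.** When $B_j$ is created, $R_j$ avoids all earlier spines. By Lemma 4, each generic vertical or horizontal line $L$ therefore meets at most $2|\mu_L|$ spines. By (1), the spines have horizontal length at most $2Z_h$ and vertical length at most $2Z_v$.

The spine $B_i$ has horizontal length $w_i/2$, so

$$\sum_{\text{spines }B_i}w_i\le4Z_h. \tag{5}$$

Its two rails have total length $9w_i$. Hence all rails cost at most $36Z_h$.

**Projections.** Fix a generic vertical line $L$ at an abscissa $x$ where no request begins or ends. Call a spine *busy* if it has a right request active at $x$. Let $g(x)$ be the number of busy spines. If $B_i$ is busy, then (4) and the position of $B_i$ give

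$$\alpha_i+w_i/4\le x\le\beta_i. \tag{6}$$

With (5), this yields $\int g(x)\,dx\le3Z_h$.

**Claim 6.** *Let $B_i$ and $B_k$ be busy, with $i$ preceding $k$. Then no active right request $[b_j,\beta_j]\times Y_j$ of $B_i$ has $Y_j\subseteq\operatorname{int}Y_k$.*

*Proof.* Suppose one does. The point $(b_j,\max Y_j)$ lies on $B_i$, so it is outside $R_k$. Its height lies in $Y_k$, and $b_j\le x\le\beta_k$. Hence $b_j<\alpha_k$.

By (6) applied to $k$, the request therefore covers the leftmost quarter of $X_k$. In particular $w_j\ge w_k/4$, while $h_j<h_k$. By (3), $j$ precedes $k$.

So the request already existed when $R_k$ was processed, and rule (a) applied to $R_k$. This contradicts the existence of $B_k$. ∎

Let $n_i$ be the number of right projections of a busy spine $B_i$ that cross $L$. By minimality, each of their heights has a *private* interval $Y_j$: an active interval of $B_i$ that contains none of the other $n_i-1$ heights. Sort the heights and take the private intervals of the first, third, fifth, and so on. This gives a family $\mathcal Y_i$ of at least $n_i/2$ pairwise disjoint intervals. By (4), they all lie in $\operatorname{int}Y_i$.

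We merge these families into one pairwise disjoint family $\mathcal D$. Start with $\mathcal D=\emptyset$ and go through the busy spines in order. At $B_k$, delete the members of $\mathcal D$ that meet $\operatorname{int}Y_k$, and then add $\mathcal Y_k$.

By Claim 6, every deleted interval contains an endpoint of $Y_k$. So at most two intervals are deleted in each step. By (2), each member of the final family carries $\mu_L$-mass at least 1. Therefore

$$\sum_i n_i\ \le\ 2\sum_i|\mathcal Y_i|\ \le\ 2\bigl(|\mathcal D|+2g(x)\bigr)\ \le\ 2|\mu_L|+4g(x).$$

Integrating over $x$, the right projections have length at most $14Z_h$. The same bound holds for the left projections by symmetry. After stretching, all projections cost at most $7\cdot28Z_h=196Z_h$.

The class therefore costs at most $(2+36+196)Z_h+2Z_v=234Z_h+2Z_v$. This proves Proposition 5. ∎

## 4. Escapes

Put $r_i=w_i+h_i$.

**Proposition 7.** *One can compute in polynomial time a network of length at most $80Z$ that contains, for every $i$, a monotone path of length at least $r_i$ starting at $s_i$.*

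### 4.1 Cut-lines

We use the folklore one-third shift. For $\sigma\in\{0,1\}$ and $k\in\mathbb Z$, let

$$\Gamma_k^\sigma=2^k\bigl(\mathbb Z+\sigma(-1)^k/3\bigr).$$

Then $\Gamma^\sigma_{k+1}\subset\Gamma^\sigma_k$. So for fixed $\sigma$, any two *cells* $(D-2^k,D]$ with $D\in\Gamma_k^\sigma$ are nested or disjoint. Also, every point of $\Gamma^0_k$ is at distance at least $2^k/3$ from $\Gamma_k^1$.

For pair $i$, choose $k$ with $2^k\le r_i<2^{k+1}$. Each shift has one cell of length $2^k$ that contains $\tau(s_i)$. Let $I_i$ be the one of these two cells with the larger right endpoint, and call that endpoint $D_i$. Then

$$|I_i|/3\ \le\ D_i-\tau(s_i)\ <\ |I_i|\ \le\ r_i\ <\ 2|I_i|. \tag{7}$$

The *cut-line* of $i$ is $\{\tau=D_i\}$. By (7), it separates $s_i$ from $t_i$.

Split the pairs into two classes by their shift. It suffices to handle one class with length $40Z$. Number its pairs by nonincreasing $D_i$, breaking ties by nonincreasing $|I_i|$. Then

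$$j\le i\ \text{ and }\ I_i\cap I_j\ne\emptyset\quad\Longrightarrow\quad I_i\subseteq I_j. \tag{8}$$

Indeed, the only alternative is $I_j\subsetneq I_i$, and then $i$ would be numbered before $j$.

### 4.2 Construction

An antidiagonal line is *critical* if it is a cut-line or contains a vertex of $G$. Subdivide $G$ at all critical lines, and direct its edges right and up. Every edge now joins two consecutive critical lines.

We sweep in order of **decreasing** $\tau$, selecting edges and opening gateways. The *gateway* of $j$, if it is opened, is the vertex $q_j$ where $M_j$ meets the cut-line of $j$.

The *label* $\ell(v)$ of a vertex $v$ is the least $j$ such that $q_j$ is open and is reachable from $v$ along selected edges. If there is no such $j$, the label is $\infty$. The label of an edge $u\to v$ is $\ell(v)$.

- A vertex $v$ *serves* $i$ if $v\ge s_i$ and $\ell(v)\le i$.
- An edge $u\to v$ *serves* $i$ if $u\ge s_i$ and $\ell(v)\le i$.

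Pair $i$ is *active* in a slab between consecutive critical lines if the slab's $\tau$-range is contained in $[\tau(s_i),D_i]$.

At each critical line we perform two steps.

1. Go through the pairs $i$ that have this cut-line, in increasing order. If no vertex on the line serves $i$, open $q_i$.
2. In the slab just below the line, select the edge of $M_j$ for every active $j$ whose gateway is open. Call these edges *forced*. Then select an inclusion-minimal set of further edges of the slab so that every active pair is served by a selected edge of the slab.

At the end, attach to each open gateway $q_j$ a rightward segment of length $2|I_j|$, called its *tail*. Output the selected edges and the tails. All steps take polynomial time.

Labels on a line are final after Step 1 on that line, because everything added later lies below it.

### 4.3 Feasibility

We maintain the following invariant. After Step 1 on a line, every pair active in the slab below is served by a vertex on the line.

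For a newly active pair, this is ensured by Step 1, since an open $q_i$ serves $i$. Suppose $v$ serves an active pair $i$. Then $v\ge s_i$ and $v\ne s_i$. The last edge of any monotone grid path from $s_i$ to $v$ serves $i$, so Step 2 can be carried out. After Step 2, the lower endpoint of a selected edge serving $i$ itself serves $i$. This proves the invariant.

When the sweep reaches $\tau(s_i)$, the only vertex on the line that can serve $i$ is $s_i$. Hence

$$\ell(s_i)\le i. \tag{9}$$

Every selected edge serves some active pair. A forced edge of $M_j$ serves $j$, and the other edges serve a pair by minimality.

**Claim 8.** *If $\ell(u)=j<\infty$, then $\tau(u)\in I_j$.*

*Proof.* We use induction along the sweep. The claim is clear if $u=q_j$. Otherwise there is a selected edge $u\to v$ with $\ell(v)=j$, and $\tau(v)\in I_j$ by induction. This edge serves an active pair $i\ge j$. Both $\tau(u)$ and $\tau(v)$ lie in $I_i$. By (8), $I_i\subseteq I_j$, and the claim follows. ∎

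Now let $j=\ell(s_i)$. By (9), Claim 8 and (8), we have $I_i\subseteq I_j$. There is a monotone path from $s_i$ to $q_j$, and it continues along a tail of length $2|I_j|\ge2|I_i|>r_i$. This is the required path.

### 4.4 Length

Fix an antidiagonal line $L=\{\tau=c\}$ in the interior of a slab.

**Forced edges and tails.** Let $j<i$ be active pairs whose gateways are both open. We claim that $M_j\cap L\notin R_i$.

Suppose otherwise, so that $M_j\cap L\ge s_i$. Since $c<D_i\le D_j$, the path $M_j$ meets the cut-line of $i$ at a vertex $v\ge s_i$. When $i$ was examined in Step 1, $q_j$ was open and was reachable from $v$ along forced edges. So $v$ served $i$, and $q_i$ would not have been opened. This proves the claim.

By Lemma 4, at most $2|\mu_L|$ active pairs have open gateways. Thus at most $2|\mu_L|$ forced edges cross $L$. Integrating over $c$ and using (7),

$$\sum_{q_j\text{ open}}|I_j|\ \le\ 3\sum_{q_j\text{ open}}\bigl(D_j-\tau(s_j)\bigr)\ \le\ 6Z. \tag{10}$$

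So the tails cost at most $12Z$.

**All selected edges.** Let $p_1,\dots,p_m$ be the points, in order along $L$, where selected edges cross $L$. Give each point the label of its edge. This is the least index of an open gateway reachable from that point.

Let $\gamma(c)$ be the number of open gateways $q_j$ with $c\in I_j$. A selected edge with label $j$ serves an active pair $i\ge j$. As in the proof of Claim 8, we get $c\in I_i\subseteq I_j$. So at most $\gamma(c)$ distinct labels occur on $L$.

**Claim 9.** *The sequence of labels has no subsequence $j,k,j,k$ with $j\ne k$.*

*Proof.* Suppose that points $a,b,a',b'$ occur in this order, with labels $j,k,j,k$. Reversing the order and renaming if necessary, assume $D_j\le D_k$.

Take selected paths from $a$ and from $a'$ to $q_j$, and from $b$ to $q_k$. View them as graphs of continuous functions of $\tau$. The path from $b$ starts between the other two, and those two coincide at $\tau=D_j$. So it meets one of them.

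Then $b$ reaches $q_j$, which gives $k\le j$. Also $a$ or $a'$ reaches $q_k$, which gives $j\le k$. This contradicts $j\ne k$. ∎

A nonempty sequence on $\gamma$ symbols, with no two equal neighbours and no subsequence $j,k,j,k$, has length at most $2\gamma-1$ [7]. Hence the labels form at most $2\gamma(c)$ maximal constant runs. At most $4\gamma(c)$ points are first or last in their run.

It remains to count the unforced edges whose crossing point $p_d$ has the same label as $p_{d-1}$ and $p_{d+1}$. By minimality, such an edge serves an active pair $i$ that no other selected edge of the slab serves.

The two neighbouring edges also have label at most $i$. They can therefore fail to serve $i$ only because their lower endpoints are not $\ge s_i$. Since $s_i$ is a grid vertex, an interior point of an edge is $\ge s_i$ exactly when the edge's lower endpoint is. So the interval $\{p\in L:p\ge s_i\}$ contains $p_d$, but neither $p_{d-1}$ nor $p_{d+1}$.

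This interval contains $R_i\cap L$. By (2), the open interval $(p_{d-1},p_{d+1})$ has $\mu_L$-mass at least 1. Each point of $L$ lies in at most two such open intervals. So there are at most $2|\mu_L|$ edges of this kind.

Adding the forced edges, the ends of runs, and the remaining edges,

$$m\le2|\mu_L|+4\gamma(c)+2|\mu_L|.$$

By (1) and (10), the selected edges have length at most $4Z+24Z=28Z$. With the tails, the class costs at most $40Z$. This proves Proposition 7. ∎

## 5. Proof of Theorem 1

Solve the relaxation, so that $Z=\mathrm{LP}$. Name the terminals of each pair so that $s_i$ is not to the right of $t_i$.

For the pairs of positive slope, take the union of four networks:

- the horizontal crossings of Proposition 5;
- the vertical crossings obtained by exchanging the axes;
- the escapes from the points $s_i$ given by Proposition 7;
- the escapes from the points $t_i$, obtained by rotating the plane by $180^\circ$.

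The total length is at most

$$(702Z_h+6Z_v)+(702Z_v+6Z_h)+80Z+80Z=868Z.$$

We show that this union contains a monotone $s_i$–$t_i$ path. We use the fact that a left-to-right path and a bottom-to-top path in a rectangle must intersect.

The escape from $s_i$ has length at least $w_i+h_i$, so it reaches the right or top side of $R_i$. Its initial part is thus a horizontal or vertical crossing $P$ that starts at $s_i$. Likewise, there is a horizontal or vertical crossing $Q$ that ends at $t_i$. By symmetry, assume that $P$ is horizontal.

If $Q$ is also horizontal, take a vertical crossing $V$ of $R_i$. Follow $V$ until it meets $Q$, and then follow $Q$. This is a vertical crossing that ends at $t_i$. So we may assume that $Q$ is vertical.

Then $P$ meets $Q$. Following $P$ to a common point, and then following $Q$, gives a monotone path from $s_i$ to $t_i$.

Pairs of negative slope are handled by reflection, at a further cost of at most $868Z$. A horizontally or vertically aligned pair has a unique Manhattan path, and every edge on it has $z_e\ge1$. The union of these paths costs at most $Z$.

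The total is at most $1737Z$, and $Z\le\mathrm{OPT}$ by Lemma 2. ∎

## 6. Consequences

Let $C=1737$. The rounding applies to every feasible fractional solution, which gives two further results.

**Corollary 10.** *The flow relaxation of planar GMMN has integrality gap at most $C$.*

*Proof.* Apply Lemma 2 to the rounded network. ∎

**Corollary 11.** *The prize-collecting version of planar GMMN, in which pair $i$ may be left unconnected for a penalty $\pi_i\ge0$, has a polynomial-time $(C+1)$-approximation.*

*Proof.* In the relaxation, let flow $i$ have a variable value $\xi_i\in[0,1]$, and add $\sum_i\pi_i(1-\xi_i)$ to the objective. Solve it, and keep the pairs with $\xi_i\ge C/(C+1)$.

The capacities $\frac{C+1}{C}z$ support unit flows for these pairs. So they can be connected with length at most $(C+1)\sum_e|e|z_e$. Every other pair pays $\pi_i\le(C+1)\pi_i(1-\xi_i)$. ∎

Our arguments use planarity throughout and do not address dimension three or higher. They also leave open whether planar GMMN has an approximation scheme.
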